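# Quasi-polynomial relaxation of the critical Ising model in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the critical temperature, the Glauber dynamics of Ising's model on $\mathbb Z^d$ is known to relax in polynomial time for $d=2$ and $d\ge5$. For $d=3$, the best available bound in a box of side $L$ was $\exp(CL)$. We prove the bound $\exp(C\log^2L)$. It holds for free and plus boundary conditions, and more generally for all subsets of the box and all nonnegative fields.

Above the critical temperature, the relaxation time in infinite volume is shown to be at most $\exp(C\log^2 2\chi)$, where $\chi$ is the susceptibility. The maximal correlation between two disjoint sets of spins, of any sizes and shapes, is then at most $1-\exp(-C\log^2 2\chi)$.

The proof goes through the random-cluster model. Slower relaxation would produce a subgraph with an almost surely unique large cluster. We show that the translates of such a cluster would need more room than the lattice contains.

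## Introduction

### Overview

- Section 0 recalls what is known about relaxation near criticality and states the results.
- Section 1 collects the random-cluster tools. It contains no new idea.
- Section 2 shows that slow relaxation forces some subgraph to carry a *giant*, that is, exactly one large cluster with overwhelming probability.
- Section 3 shows that a giant can still be recognized in every larger domain.
- Section 4 is the core of the paper. A packing theorem rules out giants below the critical point.
- Section 5 returns to Ising's model and proves the announced results.

### Conventions and notation

- The dimension $d\ge3$ is fixed and $0\le\beta\le\beta_c$. The letters $C,c$ denote positive constants depending only on $d$.
- We write $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$. Subsets of $\mathbb Z^d$ are identified with the graphs they induce.
- $\sigma^S$ is the configuration $\sigma$ with the spins of $S$ flipped.
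- As in [P], $\{X:Y\}$ is the maximal correlation of $X$ and $Y$: the supremum of $|\mathrm{Corr}(f(X),g(Y))|$ over square-integrable $f,g$.
- "Increasing" and "decreasing" are meant in the weak sense.

## 0 Motivation

### 0.1 Some results on Ising's model

For a finite $\Lambda\subset\mathbb Z^d$ and a field $h\in[0,\infty)^\Lambda$, let
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{xy\in E(\Lambda)}\sigma_x\sigma_y+\sum_{x\in\Lambda}h_x\sigma_x\Big).$$
The free boundary condition is $h=0$. The plus boundary condition is $h_x=\beta\,\#\{y\notin\Lambda:y\sim x\}$.

In the *Glauber dynamics*, each spin is resampled at rate 1 from its conditional law. Spin $x$ thus flips at rate $c_x(\sigma)=\mu(\sigma^x)/(\mu(\sigma)+\mu(\sigma^x))$. The *relaxation time* $t_{\rm rel}$ is the inverse of the spectral gap.

For $\beta<\beta_c$ there is a unique infinite-volume measure, and its susceptibility $\chi=\sum_x\langle\sigma_0\sigma_x\rangle$ is finite [ABF]. We shall use the following classical bound.

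**0.1.1 Theorem** ([AG], with [FSS]). *For $\beta<\beta_c$, one has $\chi\le C(\beta_c-\beta)^{-2}$.*

Indeed, the Aizenman–Graham inequality gives $(1+CB)\,\partial_\beta\chi\ge2d\chi^2-CB\chi$, where $B=\sum_x\langle\sigma_0\sigma_x\rangle^2$. The infrared bound gives $B\le C\sqrt\chi$. Hence $\partial_\beta\chi\ge c\chi^{3/2}$ when $\chi$ is large, and one integrates.

Peyre [P, §5.1] proved by tensorization that, in the completely analytical regime, the spectral gap is positive and there is $k<1$ with $\{\sigma_I:\sigma_J\}\le k$ for all disjoint $I,J$. He expected such decorrelation to hold for all $\beta<\beta_c$. The qualitative question is now settled: the gap is positive for all $\beta<\beta_c$ [MO], and strong spatial mixing holds there too [DSS].

What remains is to find how these constants degenerate at $\beta_c$. The prediction is a power law. It was proved at criticality for $d=2$ by Lubetzky and Sly [LS], using planar crossing estimates. For $d\ge3$, the best result I know is that of Bauerschmidt and Dagallier [BD]. For arbitrary fields it gives
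$$t_{\rm rel}\le C\exp\Big(C\int_0^\beta\chi_\Lambda(s)\,ds\Big),\tag{0}$$
where $\chi_\Lambda$ is the zero-field susceptibility of $\Lambda$. In a critical box of side $L$, this is polynomial for $d\ge5$ and yields $\exp(C\log^2L)$ for $d=4$.

For $d=3$, Theorem 0.1.1 and the infrared bound $\chi_{\Lambda_L}\le CL^2$ yield only $\exp(CL)$ at $\beta_c$, and $\exp(C/(\beta_c-\beta))$ in infinite volume.

### 0.2 Problematics

In dimension three, $\chi$ is expected to diverge like $(\beta_c-\beta)^{-1.24}$. So even exact knowledge of $\chi$ would not bring (0) below a stretched exponential. We need a bound in which $\chi$ enters only through its logarithm.

**0.2.1 Theorem.** *For every $\beta\le\beta_c$, every $\Lambda\subset\mathbb Z^d$ with $n\ge2$ sites and every field $h\ge0$,*
$$t_{\rm rel}\le\exp(C\log^2n).$$
*In particular, for $L\ge2$, the mixing time of the critical model in $\Lambda_L$ with free or plus boundary condition is at most $\exp(C\log^2L)$.*

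**0.2.2 Theorem.** *For $\beta<\beta_c$, the zero-field dynamics on $\mathbb Z^d$ satisfies*
$$t_{\rm rel}\le\exp(C\log^22\chi)\le\exp\Big(C'\log^2\big(2+\tfrac1{\beta_c-\beta}\big)\Big).$$

**0.2.3 Corollary.** *For all disjoint sets of sites $I$ and $J$, one has $\{\sigma_I:\sigma_J\}\le1-\exp(-C\log^2n)$ in the setting of Theorem 0.2.1, and $\{\sigma_I:\sigma_J\}\le1-\exp(-C\log^22\chi)$ in that of Theorem 0.2.2.*

**0.2.4 Remark.** These bounds are new for $d=3$. They stop short of the conjectured power law, by one logarithm in the exponent. Theorem 0.2.1 does not cover the torus, nor boundary conditions with both signs.

## 1 Random-cluster tools

### 1.1 Classical facts

On a finite graph with parameters $p_e\in[0,1)$, the random-cluster measure is
$$\varphi(\omega)\propto2^{k(\omega)}\prod_{e\in\omega}\frac{p_e}{1-p_e}.$$
Here $\omega$ is the set of open edges and $k(\omega)$ is the number of clusters. Clusters are regarded as sets of vertices.

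For finite $U\subset\mathbb Z^d$, let $\varphi_U$ be this measure on $U$ with $p_e=p=1-e^{-2\beta}$. A configuration on $U$ is also viewed as one on any larger set, the extra vertices being isolated. The following facts can be found in [G].

- *Monotonicity.* $\varphi_U$ satisfies the FKG inequality. Given the states of some edges, the probability that another edge is open is at most $p$, and it increases with those states and with $U$.
- *Markov property.* Given that certain sets, with union $A$, are clusters, and given their open edges, the rest of the configuration has law $\varphi_{U\setminus A}$.
- *Edwards–Sokal coupling.* Independent fair signs on the clusters give Ising's model. In particular, for $\beta<\beta_c$, the cluster of a given vertex has mean size at most $\chi$.

We use two couplings, both obtained by sampling edges one at a time from their conditional laws with common uniform variables (compare [DRT]).

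*Grand coupling.* Sampling the edges of $\Lambda$ in a fixed order gives configurations $\omega(U)\sim\varphi_U$, for all $U\subset\Lambda$ simultaneously, which increase with $U$.

*Exploration coupling.* Let $U_1\subset U_2\subset U_3$. Explore clusters of $\omega_3\sim\varphi_{U_3}$ one after another, stopping by a rule that depends on the clusters found, and let $A$ be their union. Whenever an edge is queried, sample it in all three configurations; sample the remaining edges afterwards. This gives $\omega_1\subset\omega_2\subset\omega_3$ with $\omega_i\sim\varphi_{U_i}$. Edges leaving $A$ are closed in all three. So, given all that the exploration revealed, $\omega_i$ has law $\varphi_{U_i\setminus A}$ outside $A$.

**1.1.1 Definition.** A family $\mathcal K$ of finite subsets of $\mathbb Z^d$ is *admissible* if its members have at least two points and it is stable under taking finite supersets. A *$\mathcal K$-cluster* is a cluster belonging to $\mathcal K$. We write
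$$q(U)=\varphi_U[\text{there is a }\mathcal K\text{-cluster}].$$

The function $q$ is increasing. A given vertex is isolated with probability at least $\kappa:=e^{-4d\beta_c}$, and singletons are not in $\mathcal K$. The Markov property therefore gives
$$1-q(U\cup\{x\})\ge\kappa\,(1-q(U)).\tag{1}$$

### 1.2 A Poincaré inequality

The next lemma is an $L^1$ form of the theorem of Guo and Jerrum [GJ], which rests on the canonical paths of Jerrum and Sinclair [JS]. I include the proof, since we need constants that do not depend on the $p_e$.

**1.2.1 Lemma.** *On a graph with at most $N$ vertices, let $\omega,\omega'$ be independent with law $\varphi$. For every function $F$,*
$$\mathbf E|F(\omega)-F(\omega')|\le4N^2\sum_e\varphi[G_e],\qquad\text{where }G_e(\omega)=|F(\omega\cup e)-F(\omega)|.$$

*Proof.* Put $t_e=p_e/(2-p_e)$. For an edge set $\zeta$, let $w(\zeta)=\prod_{e\in\zeta}t_e$, and let $\partial\zeta$ be its set of vertices of odd degree. Let $Z=\sum_{\partial\zeta=\emptyset}w(\zeta)$, and let $\xi$ be Bernoulli percolation with parameters $t_e$. For every vertex set $X$,
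$$\sum_{\partial\zeta=X}w(\zeta)\,\mathbf P[\zeta\cup\xi=\omega]=\#\{\zeta\subset\omega:\partial\zeta=X\}\prod_{e\in\omega}t_e\prod_{e\notin\omega}(1-t_e)\le Z\varphi(\omega),\tag{2}$$
with equality for $X=\emptyset$. Indeed, the cardinality is either $0$ or the number of even subgraphs of $\omega$. The latter is proportional to $2^{|\omega|+k(\omega)}$, and $2t_e/(1-t_e)=p_e/(1-p_e)$.

We may thus write $\omega=\alpha\cup\xi$ and $\omega'=\alpha'\cup\xi'$, with four independent sets, where $\alpha,\alpha'$ are even subgraphs with law $w/Z$.

First replace $\xi$ by $\xi'$, one edge at a time. Every intermediate configuration has law $\varphi$, so the expected change of $F$ is at most $2\sum_e\varphi[G_e]$.

Next, split $\alpha\triangle\alpha'$ into edge-disjoint cycles by a fixed rule. Pass from $\alpha$ to $\alpha'$ by switching the edges of each cycle consecutively. At the step that switches $e$, let $\zeta$ be that one of the two consecutive edge sets which does not contain $e$. The function $F$ changes by $G_e(\zeta\cup\xi')$.

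Set $\zeta'=\alpha\triangle\alpha'\triangle\zeta$. Then $\partial\zeta=\partial\zeta'$ has $0$ or $2$ elements, and $w(\zeta)w(\zeta')=w(\alpha)w(\alpha')$. Since $\zeta\triangle\zeta'=\alpha\triangle\alpha'$, the triple $(\zeta,\zeta',e)$ comes from at most two pairs $(\alpha,\alpha')$.

By (2), summing over $\zeta'$ with $\partial\zeta'=X$ gives at most $Z$, and summing over $\zeta$ gives at most $Z\varphi[G_e]$. So the expected change of $F$ in this second stage is at most $2\big(1+\binom N2\big)\sum_e\varphi[G_e]$. ∎

## 2 Slow relaxation produces a giant

**2.1 Definition.** Given an integer $V\ge1$, a cluster is *large* if it has more than $V$ vertices, and *small* otherwise. Let $N_V$ be the number of large clusters. For finite $D\subset\mathbb Z^d$, put
$$\eta(D)=\min_{V\ge1}\varphi_D[N_V\ne1].$$

Informally, $D$ carries a giant when $\eta(D)$ is tiny.

**2.2 Theorem.** *Let $|\Lambda|=n\ge2$, $h\ge0$ and $\eta=\min_{D\subset\Lambda}\eta(D)$. Then $t_{\rm rel}\le(n/\eta)^{C\log n}$.*

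*Proof.* Add a ghost vertex, joined to each $x$ by an edge of parameter $1-e^{-2h_x}$. Let $(\omega,\sigma)$ be the Edwards–Sokal pair. The ghost's cluster has sign $+$. The other clusters, which we call *free*, have independent fair signs. Then $\sigma$ has law $\mu$.

Fix a function $f$ of the spins and put
$$W(V)=\mathbf E\sum_{S\text{ free},\ |S|\le V}|f(\sigma)-f(\sigma^S)|.$$
We control $W$ at both ends of the scale, and then at each doubling of $V$.

*Single sites.* The probability that the spins equal $\sigma$ and that $\{x\}$ is a free cluster does not change if $\sigma$ is replaced by $\sigma^x$. It is therefore at most $\min(\mu(\sigma),\mu(\sigma^x))\le2\mu(\sigma)c_x(\sigma)$. Hence
$$W(1)\le2\sum_x\mu\big[c_x\,|f(\sigma^x)-f(\sigma)|\big].\tag{3}$$

*All clusters.* This step is in the spirit of Ullrich's comparison of the Swendsen–Wang and single-bond dynamics [U]. Let $\bar f(\omega)=\mathbf E[f\mid\omega]$. Resampling the signs one cluster at a time gives $\mathbf E|f-\bar f|\le W(n)$.

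If an edge $e$ joins two distinct clusters, one of them, say $S$, is free. The spin law given $\omega\cup e$ is obtained by giving $S$ the sign of the other cluster. So
$$|\bar f(\omega\cup e)-\bar f(\omega)|\le\mathbf E\big[|f(\sigma)-f(\sigma^S)|\,\big|\,\omega\big].$$
Lemma 1.2.1 now gives, for independent $\sigma,\sigma'\sim\mu$,
$$\mathbf E|f(\sigma)-f(\sigma')|\le Cn^3\,W(n).\tag{4}$$

The link between (3) and (4) is the following claim, proved below.

**2.3 Claim.** *With $T=18dn^5/\eta$, one has $W(2V)\le2T^3W(V)$ for every $V\ge1$.*

Apply it $\lceil\log_2n\rceil$ times, with $f$ the indicator of a set of $\mu$-measure at most $1/2$. By (3) and (4), the stationary flow out of that set is at least $(n/\eta)^{-C\log n}$ times its measure. The total jump rate is at most $n$, so Cheeger's inequality [LP] gives the theorem. ∎

*Proof of Claim 2.3.* Choose $\lambda$ with $e^{\lambda V}=T$. Mark each site independently with probability $1-e^{-\lambda}$. Let $D$ be the union of the free clusters that contain no mark.

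Let $\mathcal Y$ record the marks, the set $D$, the edges not inside $D$ and the spins outside $D$. Given $\mathcal Y$, the configuration $\omega_D$ inside $D$ has law $\varphi_D$, and its clusters have independent fair signs. For a cluster $S$ of $\omega_D$, put
$$\Delta_S=\mathbf E\big[|f(\sigma)-f(\sigma^S)|\,\big|\,\mathcal Y,\omega_D\big],\qquad u=\sum_{S\text{ large}}\Delta_S,\qquad s=\sum_{S\text{ small}}\Delta_S.$$
Below, $N_V$ refers to $\omega_D$. Given $(\omega,\sigma)$, the free clusters $S$ escape marking independently, with probabilities $e^{-\lambda|S|}$. Therefore
$$\mathbf Es\le W(V),\qquad\mathbf Eu\ge T^{-2}\big(W(2V)-W(V)\big),\qquad\mathbf E[u\mathbf 1_{N_V\ge2}]\le\frac nT\,\mathbf Eu.\tag{5}$$

Fix $\mathcal Y$ and regard $u$ as a function of $\omega_D$. We show that for every edge $e$ of $D$,
$$|u(\omega_D\cup e)-u(\omega_D)|\le2n\,\big(s+u\mathbf 1_{N_V\ge2}\big)(\omega_D).\tag{6}$$
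We may assume that $e$ joins distinct clusters $S_1,S_2$, with $|S_2|\le|S_1|$.

Let $\pi\sigma$ be $\sigma$ with the sign of $S_2$ reset to that of $S_1$. It has the spin law associated with $\omega_D\cup e$, and the conditional expectation of $|f(\pi\sigma)-f(\sigma)|$ is at most $\Delta_{S_2}$. Moreover,
$$(\pi\sigma)^{S_1\cup S_2}=\pi(\sigma^{S_1}),\qquad(\pi\sigma)^S=\pi(\sigma^S)\quad\text{for every other cluster }S.$$
Flipping a cluster preserves the conditional law of $\sigma$. So opening $e$ changes each such $\Delta_S$ by at most $2\Delta_{S_2}$, and the new quantity $\Delta_{S_1\cup S_2}$ is within $2\Delta_{S_2}$ of $\Delta_{S_1}$.

Thus $u$ changes by at most $2n\Delta_{S_2}+\Delta_{S_1}\mathbf 1_{S_1\text{ small}}$. If $S_2$ is small, this is at most $2ns$. If $S_2$ is large, then $N_V\ge2$ and it is at most $2nu$. This proves (6).

Given $\mathcal Y$, let $\omega_D'$ be an independent copy of $\omega_D$. Since $u$ vanishes when $N_V=0$,
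$$\eta\,\mathbf Eu\le\mathbf E\big[u(\omega'_D)\mathbf 1_{N_V(\omega_D)\ne1}\big]\le\mathbf E|u(\omega_D)-u(\omega_D')|+\mathbf E[u\mathbf 1_{N_V\ge2}].$$
Apply Lemma 1.2.1 conditionally on $\mathcal Y$, then (6) and (5). There are at most $dn$ edges, so
$$\eta\,\mathbf Eu\le9dn^4\Big(W(V)+\frac nT\,\mathbf Eu\Big)=9dn^4\,W(V)+\frac\eta2\,\mathbf Eu.$$
Hence $\mathbf Eu\le T\,W(V)$, and (5) gives the claim. ∎

## 3 Giants persist in larger domains

In a larger domain, size no longer identifies the giant. One would like to take the cluster that contains it under a monotone coupling, but that cluster might depend on the coupling. We characterize it instead as the cluster whose removal destroys the giant. The result is a quantitative relative of the monotonicity of uniqueness in percolation [HP].

**3.1 Theorem.** *Let $D\subset\mathbb Z^d$ be finite and nonempty. There is an admissible family $\mathcal K$, all of whose members meet $D$, such that for every finite $G\supset D$,*
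$$\varphi_G[\text{the number of }\mathcal K\text{-clusters is not }1]\le C|G|^5\,\eta(D).$$

*Proof.* Let $V$ achieve the minimum $\eta=\eta(D)$, and put $\varepsilon=3|D|\eta$. Define
$$a(S)=\varphi_{D\setminus S}[N_V\ge1],\qquad\mathcal K=\{S:\ |S\cap D|\ge2,\ a(S)\le1/2\}.$$
Since $a$ is decreasing, $\mathcal K$ is admissible. Let $\theta(G)$ be the $\varphi_G$-probability that there are at least two $\mathcal K$-clusters.

*First step: the domain $D$.* Suppose that a large set $S\notin\mathcal K$ is a cluster under $\varphi_D$. Then $a(S)>1/2$, so $N_V\ge2$ with conditional probability at least $1/2$. Likewise, if a small set $S\in\mathcal K$ is a cluster, then $N_V=0$ with conditional probability at least $1/2$. Summing over $S$, the expected number of clusters of each of these two kinds is at most $2|D|\eta$. Hence
$$\varphi_D[\text{there is no large }\mathcal K\text{-cluster}]\le\varepsilon,\qquad\theta(D)\le\varepsilon.\tag{7}$$
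By monotonicity, $q(G)\ge1-\varepsilon$ for all $G\supset D$. It remains to bound $\theta(G)$.

*Second step: explored sets capture the giant.* Consider an exploration coupling whose lowest configuration is $\omega_D\sim\varphi_D$, with explored set $A$. Then
$$\mathbf P\big[a(A)\le1/2,\text{ and }\omega_D\text{ has no }\mathcal K\text{-cluster inside }A\big]\le2\varepsilon.\tag{8}$$
Indeed, this event is determined by what the exploration revealed. On it, with conditional probability at least $1/2$, $\omega_D$ has no large cluster outside $A$. Then $\omega_D$ has no large $\mathcal K$-cluster at all, and (7) applies.

For an edge $e=xy$, let $B_e$ be the event that the clusters $S_x,S_y$ of its endpoints are not in $\mathcal K$, while $S_x\cup S_y\in\mathcal K$. Explore these two clusters. A $\mathcal K$-cluster of $\omega_D$ inside $S_x\cup S_y$ would lie in one of them and put it in $\mathcal K$. So (8) gives
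$$\varphi_G[B_e]\le2\varepsilon\qquad\text{for all }G\supset D.\tag{9}$$

*Third step: adding one vertex.* Let $D\subset G\subset G^+=G\cup\{x\}$ and $N=|G^+|$. Use the exploration coupling of these three domains. Explore the clusters in $G^+$ in a fixed order until a $\mathcal K$-cluster is found or nothing is left. Put
$$q^+=q(G^+\setminus A),\qquad q^-=q(G\setminus A).$$
Then $\theta(G^+)=\mathbf Eq^+$.

If the exploration finds no $\mathcal K$-cluster, then $q^-=0$. If it finds one, then $a(A)\le1/2$. By (8), except on an event of probability $2\varepsilon$, the configuration in $G$ then has a $\mathcal K$-cluster inside $A$. It has one outside $A$ with conditional probability $q^-$. Thus
$$\theta(G)\ge\mathbf Eq^--2\varepsilon.$$

By (1),
$$q^+-q^-\le\min\big(q^+,(1-q^+)/\kappa\big)\le\frac2\kappa\,q^+(1-q^+).$$
Apply Lemma 1.2.1 in $G^+\setminus A$ to the indicator that a $\mathcal K$-cluster exists. Opening $e$ changes this indicator only on $B_e$. Averaging over the exploration and using (9),
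$$2\,\mathbf E[q^+(1-q^+)]\le4N^2\sum_e\varphi_{G^+}[B_e]\le8dN^3\varepsilon.$$
Altogether, $\theta(G^+)\le\theta(G)+CN^3\varepsilon$. Starting from (7) and adding the vertices of $G\setminus D$ one at a time gives the theorem. ∎

## 4 There are no giants below the critical point

A giant has one translate for each site of the lattice. We show that giants which can each be separated from all the others need nearly two sites apiece.

### 4.1 The packing theorem

The alternating resampling below is borrowed from van den Berg, Häggström and Kahn [BHK], who used it for clusters of fixed vertices; see also [KN]. Here the clusters have no roots, and all the resampling chains are run on one probability space.

**4.1.1 Theorem.** *There is $c_0=c_0(d)>0$ with the following property. Let $\Lambda\subset\mathbb Z^d$ be finite and nonempty, let $(\mathcal K_j)_{j\in\mathcal I}$ be finitely many admissible families, and let $z\in(0,1]$. Let $E_j$ be the event that no $\mathcal K_j$-cluster belongs to any $\mathcal K_i$ with $i\ne j$. Suppose that for every $j$,*
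$$\varphi_\Lambda[E_j]\ge z,\qquad\varphi_\Lambda[\text{the number of }\mathcal K_j\text{-clusters is not }1]\le\varepsilon:=c_0z^2/|\Lambda|.$$
*Then $|\Lambda|\ge\frac95|\mathcal I|$.*

*Proof.* Let $K_j(\omega)$ be the union of the $\mathcal K_j$-clusters, and let $O_j(\omega)=\bigcup_{i\ne j}K_i(\omega)$. Both sets increase with $\omega$. Let $q_j$ be the function of Definition 1.1.1 for $\mathcal K_j$.

Take independent copies $\omega_0(\cdot),\omega_1(\cdot),\dots$ of the grand coupling on $\Lambda$. Starting from $X_0^j=\emptyset$, define
$$Y_t^j=\bigcup_{i\ne j}X_t^i,\qquad X_{t+1}^j=K_j\big(\omega_t(\Lambda\setminus Y_t^j)\big).$$
Thus each giant is resampled in the room left by the others. For $i\ne j$ we have $Y_t^i\supset X_t^j$, and therefore
$$Y_{t+1}^j\subset O_j\big(\omega_t(\Lambda\setminus X_t^j)\big).\tag{10}$$
This inclusion lets us study each index separately. Put $\gamma=\kappa/30$. We prove the following claim below.

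**4.1.2 Claim.** *If $c_0$ is small enough, then $\mathbf E\,q_j(\Lambda\setminus X_t^j)\le\gamma$ for every $j$ and all sufficiently large $t$.*

Take $c_0\le1/2$ and $t$ large. Since $q_j(\Lambda)\ge1/2$, the claim at time $t+1$ gives $\mathbf P[X_{t+1}^j=\emptyset]\le2\gamma$. Equivalently,
$$\mathbf E\big[1-q_j(\Lambda\setminus Y_t^j)\big]\le2\gamma.$$

Let $B_j=X_t^j\setminus Y_t^j$. If $|B_j|\le1$, then $\Lambda\setminus Y_t^j$ is contained in $\Lambda\setminus X_t^j$ together with at most one extra site. By (1), in that case
$$1\le q_j(\Lambda\setminus X_t^j)+\kappa^{-1}\big(1-q_j(\Lambda\setminus Y_t^j)\big).$$
So $\mathbf P[|B_j|\le1]\le\gamma+2\gamma/\kappa\le1/10$, and $\mathbf E|B_j|\ge9/5$. The sets $B_j$ are pairwise disjoint subsets of $\Lambda$, which proves the theorem. ∎

*Proof of Claim 4.1.2.* Fix $j$, and drop it from $K_j$, $O_j$ and $q_j$. Let $\nu=\varphi_\Lambda[\,\cdot\mid E_j]$. For an increasing function $F$ from subsets of $\Lambda$ to $[0,1]$, put
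$$\mathsf RF(Y)=\varphi_{\Lambda\setminus Y}[F(K)],\qquad\mathsf TF(X)=\varphi_{\Lambda\setminus X}[\mathsf RF(O)].$$
Then $\mathsf RF$ is decreasing and $\mathsf TF$ is increasing. By (10),
$$\mathbf E\,F(X^j_{t+2})\ge\mathbf E\,\mathsf TF(X_t^j).\tag{11}$$
We show that $\mathsf T$ almost preserves the law of $K$ under $\nu$, and regenerates it at rate $z$.

First, by the Markov property,
$$\nu[q(\Lambda\setminus K)]\le\frac1z\Big(\varphi_\Lambda[K=\emptyset]+\sum_{S\in\mathcal K_j}\varphi_\Lambda[S\text{ is a cluster}]\,q(\Lambda\setminus S)\Big)\le\frac{2|\Lambda|\varepsilon}z=:\varepsilon'.\tag{12}$$
Indeed, the sum is the expected number of $\mathcal K_j$-clusters on the event that there are at least two, so it is at most $|\Lambda|\varepsilon$. Note that $\varepsilon'=2c_0z$.

Condition on the clusters that make up $O$. This determines whether $E_j$ occurs, and on $E_j$ the set $K$ lies outside $O$. The remaining configuration has law $\varphi_{\Lambda\setminus O}$, conditioned on having no $\mathcal K_i$-cluster with $i\neq j$. That event is decreasing, so FKG gives
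$$\nu[\mathsf RF(O)]\ge\nu[F(K)].\tag{13}$$

Condition instead on the clusters that make up $K$. This also determines $E_j$, and on $E_j$ the set $O$ lies outside $K$. The remaining configuration has law $\varphi_{\Lambda\setminus K}$, conditioned on having no $\mathcal K_j$-cluster. This conditioning changes the law by $q(\Lambda\setminus K)$ in total variation. By (12) and (13),
$$\nu[\mathsf TF(K)]\ge\nu[\mathsf RF(O)]-\varepsilon'\ge\nu[F(K)]-\varepsilon'.\tag{14}$$

Finally, restricting to $E_j$ and using (13),
$$\mathsf TF(\emptyset)=\varphi_\Lambda[\mathsf RF(O)]\ge z\,\nu[F(K)].\tag{15}$$

Now take $F(X)=1-q(\Lambda\setminus X)$. Let $m_i=\mathsf T^iF(\emptyset)$, which is the minimum of $\mathsf T^iF$, and let $k=\lceil z^{-1}\log(2/\gamma)\rceil$. By (12) and (14),
$$\nu[\mathsf T^iF(K)]\ge b:=1-(k+1)\varepsilon'\qquad\text{for }i\le k.$$
For $c_0$ small enough, $b\ge1-\gamma/2$. Applying (15) to $\mathsf T^iF-m_i$ gives $m_{i+1}\ge m_i+z(b-m_i)$. Hence $m_k\ge b-(1-z)^k\ge1-\gamma$. By (11), $\mathbf E\,F(X_t^j)\ge m_k$ for all $t\ge2k$, which is the claim. ∎

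### 4.2 Using translation invariance

**4.2.1 Theorem.** *For $\beta<\beta_c$, $L\ge1$ and every $D\subset\Lambda_L$, one has $\eta(D)\ge(2L\chi)^{-C}$.*

*Proof.* Suppose that $\eta(D)<(2L\chi)^{-C}$, with $C$ to be chosen large. Then $D\ne\emptyset$. Let $\mathcal K$ be the family of Theorem 3.1, and let $\mathcal K_v$ be its translate by $v\in\mathbb Z^d$. Put
$$r=3dL,\qquad\ell=\lceil4\chi|\Lambda_L|\rceil,\qquad\delta=\frac1{4|\Lambda_{2L+\ell}|},\qquad G=\Lambda_{3L+2r+\ell}.$$
Both $|G|$ and $1/\delta$ are bounded by fixed powers of $2L\chi$. So, for $C$ large enough, Theorem 3.1 gives
$$\varphi_U[\text{the number of }\mathcal K_v\text{-clusters is not }1]\le\min\big(\delta,\ c_0\delta^4/|G|\big)\tag{16}$$
whenever $D+v\subset U\subset G$.

Order $\mathbb Z^d$ lexicographically. Let $E_v^-$ be the event that no cluster belongs both to $\mathcal K_v$ and to some $\mathcal K_w$ with $w<v$. Define $E_v^+$ likewise with $w>v$. Both events are decreasing.

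By Markov's inequality, with $\varphi_G$-probability at least $3/4$, every cluster meeting $\Lambda_L$ has at most $\ell$ vertices. By (16), with probability at least $1/2$ there is then a $\mathcal K_0$-cluster $S\subset\Lambda_{L+\ell}$. For this cluster, $\{v:S\in\mathcal K_v\}$ is a nonempty subset of $\Lambda_{2L+\ell}$, so it has a least element.

By the pigeonhole principle, there is a deterministic $v_0\in\Lambda_{2L+\ell}$ such that, with probability at least $2\delta$, some cluster belongs to $\mathcal K_{v_0}$ and to no $\mathcal K_w$ with $w<v_0$. If this is the only $\mathcal K_{v_0}$-cluster, then $E^-_{v_0}$ occurs. So (16) gives $\varphi_G[E_{v_0}^-]\ge\delta$.

Let $\mathcal I=\Lambda_r$ and $\Lambda=\Lambda_{r+L}$. For $j\in\mathcal I$ we have $\Lambda-j+v_0\subset G$. By translation invariance and monotonicity,
$$\varphi_\Lambda[E_j^-]=\varphi_{\Lambda-j+v_0}[E_{v_0}^-]\ge\varphi_G[E_{v_0}^-]\ge\delta.$$
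The same argument with greatest elements gives $\varphi_\Lambda[E_j^+]\ge\delta$. By FKG, $\varphi_\Lambda[E_j^-\cap E_j^+]\ge\delta^2$.

Together with (16), this verifies the hypotheses of Theorem 4.1.1 with $z=\delta^2$. Hence $|\Lambda|\ge\frac95|\mathcal I|$. But $|\Lambda|/|\mathcal I|\le(1+L/r)^d\le e^{1/3}<\frac95$, a contradiction. ∎

**4.2.2 Remark.** The susceptibility served only to find a polynomial scale $\ell$ at which the clusters meeting $\Lambda_L$ are confined. The one-arm bound in Pei's recent preprint [Pe] provides such a scale directly at $\beta_c$. This gives a second route to Theorem 0.2.1, avoiding Theorem 0.1.1.

## 5 Back to Ising's model

### 5.1 The critical point

*Proof of Theorem 0.2.1.* The dynamics is a product over the connected components of $\Lambda$, and a single site has relaxation time 1. So we may assume that $\Lambda$ is connected and, after a translation, contained in $\Lambda_n$.

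Put $\beta'=\beta(1-1/n)$. Then $\beta_c-\beta'\ge\beta_c/n$, so $\chi(\beta')\le Cn^2$ by Theorem 0.1.1. Theorem 4.2.1 gives $\eta(D)\ge n^{-C}$ at $\beta'$, for all $D\subset\Lambda$. By Theorem 2.2, the relaxation time at $\beta'$ is at most $\exp(C\log^2n)$.

The ratio of the Ising measures at $\beta$ and $\beta'$ lies between $e^{-2d\beta_c}$ and $e^{2d\beta_c}$. Their variances are therefore comparable up to constants, and so are their Dirichlet forms
$$\mathcal E(f)=\frac12\sum_{\sigma,x}\frac{\mu(\sigma)\mu(\sigma^x)}{\mu(\sigma)+\mu(\sigma^x)}\big(f(\sigma^x)-f(\sigma)\big)^2.$$
This proves the bound at $\beta$.

Finally, the mixing time is at most $t_{\rm rel}\log(4/\min_\sigma\mu(\sigma))$ [LP]. For free or plus boundary condition, this is at most $Cn\,t_{\rm rel}$. ∎

### 5.2 Approaching the critical point

The passage to infinite volume uses Holley's recursion for attractive systems [H]; see also [MO].

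*Proof of Theorem 0.2.2.* Run the dynamics on $\mathbb Z^d$ from all plus and from all minus, with the same clocks and uniform variables. Let $\psi(t)$ be the probability that they disagree at the origin at time $t$. It is decreasing in $t$. By symmetry, it equals the mean spin at time $t$ starting from all plus.

By monotonicity, this mean increases if the spins outside $\Lambda_L$ are frozen to plus. So Theorem 0.2.1 gives
$$\psi(t_L)\le\langle\sigma_0\rangle^+_{\Lambda_L}+2^{-L},\qquad t_L=\exp(C\log^2L).\tag{17}$$

By the pigeonhole principle, there is $r\le C\chi$ with $2d\beta\sum_{|x|_\infty=r}\langle\sigma_0\sigma_x\rangle\le1/2$. Iterating the Simon–Lieb inequality [S, L] with translates of $\Lambda_r$ gives
$$\langle\sigma_0\rangle^+_{\Lambda_L}\le2^{-\lfloor L/(r+1)\rfloor}\le2e^{-cL/\chi}.\tag{18}$$

Next, for $t\ge1$, the spin at the origin at time $2t$ depends only on the time-$t$ spins in $\Lambda_{Ct}$ and on later updates, except on an event of probability $e^{-t}$. Outside that event, a disagreement at time $2t$ requires two independent events:

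- a disagreement somewhere in $\Lambda_{Ct}$ at time $t$;
- a disagreement at the origin at time $2t$ between the two extreme dynamics restarted at time $t$.

Thus there is a constant $M$ such that
$$\psi(2t)\le Mt^d\psi(t)^2+e^{-t}\qquad(t\ge1).$$
Put $M'=2^{d+1}M$. Suppose that $t_0$ exceeds a suitable constant and that $\psi(t_0)\le e^{-1}/(M't_0^d)$. Then induction on $k$ gives
$$\psi(2^kt_0)\le\frac{e^{-2^k}}{M'(2^kt_0)^d}.$$
So $\psi(t)\le Ce^{-t/2t_0}$. Every local function then relaxes uniformly at rate at least $1/2t_0$. Local functions are dense in $L^2$, so the spectral theorem gives $t_{\rm rel}\le2t_0$ (compare [P, §0.3]).

By (17) and (18), the hypothesis on $t_0$ holds for $t_0=t_L$ with $L=\lceil M''\chi^2\rceil$, if $M''$ is a large enough constant. This gives the first inequality of the theorem. The second follows from Theorem 0.1.1. ∎

### 5.3 Maximal correlations

*Proof of Corollary 0.2.3.* It suffices to show that
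$$1-\{\sigma_I:\sigma_J\}\ge\min\Big(\frac18,\ \frac1{32d^2\,t_{\rm rel}}\Big).$$
By approximation we may assume that $I$ and $J$ are finite.

Let $P_x$ be the conditional expectation given all spins except $\sigma_x$. These orthogonal projections commute unless the sites are neighbours, and $\mathcal E(F)=\sum_x\|(1-P_x)F\|^2$.

We use the detectability lemma in the form of [AAV]. Take finitely many orthogonal projections $P_x$, each commuting with all but at most $m$ of the others, and let $F$ be the image of $f$ under their product, in any order. Then
$$\sum_x\|(1-P_x)F\|^2\le m^2\big(\|f\|^2-\|F\|^2\big).$$

Let $f(\sigma_I)$ and $g(\sigma_J)$ be centred, of norm 1, with correlation $\rho\ge7/8$. Let $\Pi_0$ and $\Pi_1$ be the products of the $P_x$ over the even and the odd sites of $I$. Both are orthogonal projections that fix $g$. So $F=\Pi_1\Pi_0f$ satisfies
$$1-\|F\|^2=\|f-\Pi_0f\|^2+\|\Pi_0f-F\|^2\le2\|f-g\|^2=4(1-\rho)\le\tfrac12.$$

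The function $F$ is centred and local. The $P_x$ with $x\notin I$ fix $f$, so we may insert any finite number of them at the start of the product. The detectability lemma with $m=2d$ then gives
$$\frac1{2t_{\rm rel}}\le\mathcal E(F)\le16d^2(1-\rho).$$
This is the required bound. ∎

**5.3.1 Remark.** The proof loses one power of $n$ at each of the $\log_2n$ doublings of Claim 2.3. A polynomial bound at criticality would follow if this loss could be made a constant.
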